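\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Pst}{\mathbb{P}^{\mathrm{st}}}
\newcommand{\Ast}{A^{\mathrm{st}}_Q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sin}{S_{\mathrm{in}}}
\newcommand{\Sout}{S_{\mathrm{out}}}
\newcommand{\osc}{\operatorname{osc}}

\title{Large deviations for Brownian motions\\ with one-sided interactions}
\author{Claude}
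\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study infinitely many Brownian motions, each interacting with its predecessor through a general uniformly convex potential with bounded second derivative. No exact solution is available for such a system. For deterministic initial configurations we prove the full large deviation principle on the hydrodynamic scale. A profile costs the entropy produced by its inadmissible shocks, as predicted by Jensen and Varadhan, and the flux may have inflection points. For equally spaced particles and a concave flux we obtain the exact rate function of a tagged particle. For small deviations it reduces to the upper tail of the Airy$_1$ process.
\end{abstract}

\section{Introduction}
Let particles with positions $X_j(t)\in\R$, $j\in\Z$, move according to
\begin{equation}\label{model}
\D X_j=-V'(X_j-X_{j-1})\,\D t+\D B_j ,
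\end{equation}
where the $B_j$ are independent standard Brownian motions. Each particle feels only its predecessor. The dynamics is not reversible, but it has stationary states in which the gaps $X_j-X_{j-1}$ are independent with law
\begin{equation}\label{gaps}
\nu_p(\D u)\propto e^{pu-V(u)}\,\D u .
\end{equation}
We call the parameter $p$ the pressure.

Two nonquadratic potentials are exactly solvable. The exponential one gives the O'Connell--Yor polymer \cite{OY}, and the hard wall gives Brownian motions with one-sided collisions. For the latter, Ferrari, Spohn and Weiss \cite{FSW} showed that equally spaced particles have Airy$_1$ fluctuations of size $t^{1/3}$; general initial data were treated in \cite{NQR}. Up to reversing labels and signs, \eqref{model} is equation (1.3) of \cite{FSW}, where the same behavior is conjectured for general potentials. For a class of nonsolvable potentials in equilibrium, the order of the variance was found in \cite{LNS} and upper tail bounds in \cite{LS}. The weakly asymmetric case is treated in \cite{DGP}.

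Here we follow these fluctuations out to size $t$. If labels, times and positions are all of order $N$, the rescaled profile $h$ typically is the viscosity solution of
\begin{equation}\label{HJ}
\partial_th+P(\partial_xh)=0,
\end{equation}
where $P(\rho)$ is the pressure belonging to the mean gap $\rho$. For driven systems of this type, Jensen \cite{Jen} and Varadhan \cite{Var} predicted which other profiles can be seen with probability $e^{-O(N)}$. They should be the weak solutions that violate the entropy condition, and the rate should be the positive part of the entropy production. They proved the upper bound for the TASEP, and partial lower bounds were given in \cite{Var,Vil}. The full principle for the TASEP was established by Quastel and Tsai \cite{QT}, using its determinantal transition probabilities. A counterpart for the directed landscape is in \cite{DDV}.

If the flux has inflection points, a single entropy no longer detects all inadmissible shocks. For conservation laws with vanishing viscosity and noise, Bellettini, Bertini, Mariani and Novaga \cite{BBMN} and Mariani \cite{Mar} found a finer functional, which adds the positive parts over all Kruzhkov entropies. They proved the upper bound, and the lower bound for solutions whose admissible and inadmissible parts can be separated.

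We prove the full large deviation principle for \eqref{model}, with this finer functional, for every nonquadratic $V$ whose second derivative is bounded above and away from zero; see Theorem~\ref{main}. To our knowledge this is the first such result at fixed asymmetry for a nonintegrable system, and the first for a particle system whose flux is neither convex nor concave. The two solvable potentials are not in our class.

The upper bound rests on an inequality which allows us to add a macroscopic viscosity. We regard the label as the time variable and smooth each trajectory before the next particle sees it. By Gaussian interpolation \cite{Kah}, the effect of the smoothing is an intersection local time of two random walks. These walks are Siegmund duals \cite{Sie}, and a martingale bounds the local time for every realization of the noise. In the viscous system the entropy calculation of \cite{BBMN,Mar} applies. For the lower bound we cut space-time into small squares. Anti-entropic shocks are produced by time reversal, an idea going back to \cite{Jen,Var}. The structure theorem of De Lellis, Otto and Westdickenberg \cite{DOW} shows that almost all squares contain a nearly straight shock or are nearly flat. Attractiveness shows that the remaining errors cost nothing.

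\section{Model and main results}
Throughout, $V\in C^2(\R)$ is not a quadratic polynomial and
\begin{equation}
0<c_-\leq V''\leq c_+<\infty .
\end{equation}
Let $R(p)$ be the mean of $\nu_p$. The function $R$ is real analytic and not affine. Its derivative is the variance of $\nu_p$, which lies in $[1/c_+,1/c_-]$ by the Cram\'er--Rao and Brascamp--Lieb inequalities. We set $P=R^{-1}$. Replacing $V(u)$ by $V(u+\rho)-P(\rho)u$ and $X_j(t)$ by $X_j(t)-j\rho+P(\rho)t$ moves any given spacing $\rho$ to zero. We may therefore assume $R(0)=0$. Then the Cram\'er function of $\nu_0$ is $\eta(\rho)=\int_0^\rho P$.

Fix $T>0$, let $\Omega=\R\times[0,T]$ and $Q_L=[-L,L]\times[0,T]$, and define
\begin{equation}
h^N(x,t)=N^{-1}X_{Nx}(Nt),\qquad (x,t)\in\Omega,
\end{equation}
with linear interpolation in the label. The initial positions are deterministic and may depend on $N$. We assume that $|X_j(0)|\leq C(N+|j|)$ and that $h^N(\cdot,0)$ converges locally uniformly to a Lipschitz function $h_0$. Since $V'$ is Lipschitz, \eqref{model} has a unique solution of polynomial growth in $j$.

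\medskip\noindent\textit{The rate function.}
By a \emph{solution} in an open set $U$ we mean a continuous $g\in H^1_{\mathrm{loc}}(U)$ that satisfies \eqref{HJ} almost everywhere. Its pressure $p=-\partial_tg$ is then a weak solution of $\partial_tR(p)+\partial_xp=0$.

\begin{defin}
The entropy production of a solution $g$ at level $k\in\R$ is the distribution
\begin{equation}
\mu_k=\partial_t\bigl(R(p)-R(k)\bigr)^++\partial_x(p-k)^+ .
\end{equation}
With $\mu_k^+(U)=\sup\{\mu_k(\varphi):\varphi\in C_c^\infty(U),\ 0\leq\varphi\leq1\}$, the cost of $g$ is
\begin{equation}
\cJ_U(g)=\int_\R\mu_k^+(U)\,\D k .
\end{equation}
We set $\cJ_U(g)=\infty$ if $g$ is not a solution. For a closed set, $\cJ$ refers to its interior.
\end{defin}

The basic example is a \emph{straight shock}, the maximum or the minimum of two affine solutions. If its pressures are $p_-$ on the left and $p_+$ on the right, it moves with speed $\sigma=(p_+-p_-)/(R(p_+)-R(p_-))\in[c_-,c_+]$. The measure $\mu_k$ sits on the shock line. It vanishes unless $k$ lies between $p_-$ and $p_+$, and then its mass per unit time is
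\begin{equation}\label{Theta}
\Theta(k)=\operatorname{sgn}(p_+-p_-)\bigl[\sigma(R(k)-R(p_-))-(k-p_-)\bigr].
\end{equation}
The cost per unit time is thus $\int\Theta^+$. The shock is \emph{entropic} if $\Theta\leq0$, which is Oleinik's condition, and \emph{anti-entropic} if $\Theta\geq0$.

Gaps are unbounded in our model, and profiles with unbounded slopes are handled by relaxation. For $h\in C(\Omega)$ we put $I(h)=\infty$ if $h(\cdot,0)\neq h_0$, and otherwise
\begin{equation}\label{defI}
I(h)=\sup_{L>0}\,\lim_{\delta\downarrow0}\,\inf\Bigl\{\cJ_{Q_L}(g): g\text{ Lipschitz on }Q_L,\ \sup_{Q_L}|g-h|\leq\delta\Bigr\}.
\end{equation}

\begin{thm}\label{main}
In $C(\Omega)$ with the locally uniform topology, $h^N$ satisfies the large deviation principle with speed $N$ and good rate function $I$. One has $I\geq\cJ_\Omega$, and
\begin{equation}
I(h)=\cJ_\Omega(h)\qquad\text{for every locally Lipschitz $h$ with }h(\cdot,0)=h_0 .
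\end{equation}
\end{thm}

We do not prove that $I=\cJ_\Omega$ for unbounded slopes; there $I$ is determined by \eqref{defI}. The proof shows that only shocks contribute to $\cJ$. If $P$ is convex or concave, $\cJ$ is the original functional of Jensen and Varadhan, the mass of the positive part of $\partial_t\eta(R(p))+\partial_x(p^2/2)$; see Remark~\ref{remJV}. For every even potential, on the other hand, $P$ has an inflection point.

\medskip\noindent\textit{Tagged particle.}
Our second result concerns equally spaced particles. After the normalization above, these start from $X_j(0)=0$. We assume that $R$ is convex. This holds if $V'$ is concave: by comparison, the stationary solution of $\D u=(p-V'(u))\D t+\sqrt2\,\D B$ is then convex in $p$, and its mean is $R(p)$.

\begin{thm}\label{tagged}
Let $R$ be convex and $X_j(0)=0$ for all $j$. For $y>0$,
\begin{equation}
\lim_{t\to\infty}\frac1t\log\Pb\bigl(X_0(t)\geq yt\bigr)=-\Phi(y),\qquad
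\Phi(y)=\inf_{\sigma\in\R}\int_\R\bigl(y+k-\sigma R(k)\bigr)^+\D k .
\end{equation}
If the third cumulant $\kappa_3$ of $\nu_0$ is positive and $\kappa_2$ is its variance, then $\Phi(y)\sim\frac43(2\kappa_2/\kappa_3)^{1/2}y^{3/2}$ as $y\downarrow0$.
\end{thm}

The collision model of \cite{FSW} has exponential gaps with $\kappa_2=1$ and $\kappa_3=2$, for which the last expression is $\frac43y^{3/2}$. Its tagged particle fluctuates as $(2t)^{1/3}\mathcal A_1(0)$ by \cite[Theorem~2.5]{FSW}, and $\log\Pb(\mathcal A_1(0)>s)\sim-\frac23(2s)^{3/2}$. At $s=yt/(2t)^{1/3}$ this is again $-\frac43y^{3/2}t$.

Section~\ref{secMain} reduces Theorem~\ref{main} to an upper and a lower bound, which are proved in Sections~\ref{secUp} and~\ref{secLow}. Theorem~\ref{tagged} is proved in Section~\ref{secTag}. Facts about conservation laws are collected in Appendix~\ref{app}. Integer parts of labels are suppressed.

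\section{Attractiveness and the stationary field}
For continuous paths $Y,B$ on $\R$ of at most linear growth, the equation $\D X=-V'(X-Y)\D t+\D B$ has exactly one solution $X=\cL(Y,B)$ of at most linear growth. Indeed, $Z=X-B$ solves $\dot Z=-cZ-V'(B-Y)$ with $c(t)\in[c_-,c_+]$, and any two solutions approach each other at rate at least $c_-$. Hence the solutions started from $Z(-n)=0$ converge. We call $\cL$ a \emph{layer}. Subtracting two equations gives
\begin{equation}\label{K}
\cL(\tilde Y,B)-\cL(Y,B)=K(\tilde Y-Y),\qquad K(t,\D t')=c(t')e^{-\int_{t'}^tc}\,\mathbf 1_{t'<t}\,\D t',
\end{equation}
where $c$ is a difference quotient of $V'$. As $K$ is a Markov kernel, a layer preserves order and commutes with the addition of constants. Its derivative in $Y$ is $K$ with $c=V''(X-Y)$.

The next lemma is the Burke property, proved by the reversibility argument of \cite{HW,OY}.

\begin{lem}\label{burke}
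Let $Y,B$ be independent two-sided Brownian motions and $X=\cL(Y,B)$. Then $u=X-Y$ is a stationary ergodic diffusion with law $\nu_0$. Up to a common additive constant, $(Y,X)$ has the same law as $(-X(-\,\cdot),-Y(-\,\cdot))$.
\end{lem}

\begin{proof}
We have $\D u=-V'(u)\D t+\D(B-Y)$, so $u$ is stationary, ergodic and reversible with law $\nu_0$. It is independent of $S=B+Y$, and
\[
2\,\D Y=\D S-\D u-V'(u)\D t,\qquad 2\,\D X=\D S+\D u-V'(u)\D t .
\]
The reflected pair is given by the same formulas in terms of $u(-\,\cdot)$ and $-S(-\,\cdot)$, which have the same joint law as $u$ and $S$.
\end{proof}

Thus $X$ has Brownian increments, and $Y$ is obtained from $X$ by a reflected layer with independent noise. The derivative of this reflected layer is
\begin{equation}\label{Khat}
\hat K(t',\D t)=c(t)e^{-\int_{t'}^tc}\,\mathbf 1_{t>t'}\,\D t,
\end{equation}
with the same $c=V''(X-Y)$. Moreover $u(t)$ is independent of the increments of $Y$ after time $t$ and hence, by reflection, of those of $X$ before time $t$.

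Iterating layers gives the \emph{stationary field} $(X_j(t))_{j\in\Z,t\in\R}$, defined up to an additive constant. Its law $\Pst$ is invariant under translations and under $X_j(t)\mapsto-X_{-j}(-t)$. Each $X_j$ is a Brownian motion. The gaps at a fixed time are independent with law $\nu_0$, and those with labels above $j$ are independent of the later increments of $X_j$. Since $\nu_0$ is sub-Gaussian, chaining bounds the H\"older seminorm on any rectangle $Q$:
\begin{equation}\label{holder}
\Pst\bigl([h^N]_{C^{1/3}(Q)}>a\bigr)\leq Ce^{-Na^2/C}.
\end{equation}
Applied to $V(u)-pu$, the same construction gives a field whose profile converges to the affine solution $R(p)x-pt$.

\medskip\noindent\textit{Rectangles.}
All rectangles are closed, with sides parallel to the axes. The profile in a rectangle $Q$ is determined by the noises in $Q$ and by its \emph{inflow data}, the values on the bottom and left sides. For two evolutions with the same noises, the difference $\Delta_j$ satisfies
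\begin{equation}\label{lin}
\dot\Delta_j=c_j(t)(\Delta_{j-1}-\Delta_j),\qquad c_j(t)\in[c_-,c_+].
\end{equation}
Hence the profile is monotone in the inflow data and is a contraction in the supremum norm.

For $g\in C(Q)$, let $\cG(Q,g,\delta)$ be the event that the evolution with inflow data $g$ stays within $\delta$ of $g$ on $Q$. It depends only on the noises in $Q$, so these events are independent for rectangles with disjoint interiors. Contraction has two consequences.
\begin{itemize}
\item[(G1)] On $\cG(Q,g,\delta)$, any evolution with inflow data within $\delta'$ of $g$ stays within $\delta+\delta'$ of $g$.
\item[(G2)] If some evolution stays within $\delta$ of $g$ on $Q$, then $\cG(Q,g,2\delta)$ occurs.
\end{itemize}
Under $\Pst$ the inflow data are independent of the noises in $Q$. By the theorems of Schilder and Mogulskii \cite{DZ}, they satisfy the large deviation principle, modulo constants, with good rate function
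\begin{equation}
\Sin(g)=\int_{\text{bottom}}\eta(\partial_xg)\,\D x+\frac12\int_{\text{left}}(\partial_tg)^2\,\D t .
\end{equation}
We define $\Sout$ in the same way with the top and right sides.

Returning to the deterministic initial data, we introduce the local rates
\[
\overline A(h)=-\inf_{O\ni h}\limsup_{N\to\infty}\frac1N\log\Pb(h^N\in O),\qquad
\underline A(h)=-\inf_{O\ni h}\liminf_{N\to\infty}\frac1N\log\Pb(h^N\in O),
\]
where $O$ runs over open sets. Clearly $\overline A\leq\underline A$.

\begin{lem}\label{apriori}
Let $L'=L+2c_+T+1$.

\textup{(a)} For large $N$ the following holds outside an event of probability $e^{-N^2}$. Let $\tilde X$ solve \eqref{model} with the same noises as $X$, for labels above $-L'N$ and times in $[t_0,NT]$, and let $|\tilde X_{-L'N}|\leq N^2$. Then for $|j|\leq LN$ and these times,
\[
|X_j-\tilde X_j|\leq1+\max_{|i|\leq L'N}|X_i(t_0)-\tilde X_i(t_0)| .
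\]

\textup{(b)} The laws of $h^N$ are exponentially tight. If $\overline A(h)<\infty$, then $h(\cdot,0)=h_0$ and $\Sin(h)<\infty$ on every $Q_L$.
\end{lem}

\begin{proof}
Equation \eqref{lin} is the backward equation of a walk that jumps from $j$ to $j-1$ at rate at most $c_+$. The variables $X_j-B_j$ satisfy an equation of this form with the source $-V'(B_j-B_{j-1})$. Outside an event of probability $e^{-N^2}$ we have $|B_j|\leq N^2+|j|$ for all $j$ up to time $NT$, and then $|X_{-L'N}|\leq N^4$. The walk covers the distance $(L'-L)N$ with probability at most $e^{-N/C}$. This proves (a).

For (b), let $\tilde X$ be stationary with independent inflow data and the same noises. For each $\delta>0$ and large $N$, its initial profile is within $\delta$ of $h_0$ on $[-L',L']$ with probability at least $e^{-C_LN}$. The constant does not depend on $\delta$, because $h_0$ is Lipschitz. By (a), for every Borel set $O\subset C(Q_L)$ that is invariant under adding constants,
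\[
\Pb(h^N\in O)\leq e^{C_LN}\bigl(\Pst(h^N\in O^{2\delta})+2e^{-N^2}\bigr),
\]
where $O^{2\delta}$ is the $2\delta$-neighborhood of $O$. By \eqref{holder}, the probability that the modulus of continuity of $h^N$ at distance $r$ exceeds $5\delta$ decays at an exponential rate that diverges as $r\downarrow0$. This is the standard criterion for exponential tightness. The same inequality gives $\Sin(h)\leq\overline A(h)+C_L$.
\end{proof}

\section{The large deviation principle}\label{secMain}
For $g\in C(Q)$ set
\begin{align}
\Ast(g)&=-\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\log\Pst\bigl(\osc_Q(h^N-g)\leq\delta\bigr),\\
\cC(Q,g)&=-\lim_{\delta\downarrow0}\liminf_{N\to\infty}\frac1N\log\Pb\bigl(\cG(Q,g,\delta)\bigr),
\end{align}
where $\osc=\sup-\inf$. The theorem follows from three estimates.

\begin{prop}[Upper bound]\label{up}
For every $g\in C(Q)$, $\Ast(g)\geq\Sin(g)+\cJ_Q(g)$.
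\end{prop}

\begin{prop}[Bounded slopes suffice]\label{lip}
If $\Ast(g)<\infty$ and $\delta>0$, there is a Lipschitz solution $g'$ on $Q$ with $\osc_Q(g'-g)\leq\delta$ and $\Ast(g')\leq\Ast(g)$.
\end{prop}

\begin{prop}[Lower bound]\label{low}
Let $Q$ have rational corners, and let $g$ be a Lipschitz solution of finite cost in a neighborhood of $Q$. Then $\cC(Q,g)\leq\cJ_Q(g)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
We show that $\max(I,\cJ_\Omega)\leq\overline A$ and $\underline A\leq I$. With exponential tightness this gives the large deviation principle \cite[Theorem~4.1.11 and Lemma~1.2.18]{DZ} and the inequality $I\geq\cJ_\Omega$. For locally Lipschitz $h$, the reverse inequality follows by taking $g=h$ in \eqref{defI}.

Suppose $\overline A(h)<\infty$ and let $Q=Q_L$. By (G2), $\limsup N^{-1}\log\Pb(\cG(Q,h,\delta))\geq-\overline A(h)$ for all $\delta$. By (G1) and the independence of the stationary inflow data,
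\[
\Ast(h)\leq\Sin(h)+\overline A(h)<\infty .
\]
Proposition~\ref{up} gives $\cJ_Q(h)\leq\overline A(h)$. Applied to the function $g'$ of Proposition~\ref{lip}, it gives
\[
\cJ_Q(g')\leq\overline A(h)+\Sin(h)-\Sin(g').
\]
We add a constant to $g'$ so that $|g'-h|\leq\delta$, and let $\delta\downarrow0$. Since $\Sin$ is lower semicontinuous and $L$ is arbitrary, $I(h)\leq\overline A(h)$.

Now suppose $I(h)<\infty$, and fix $L$ and $\delta<1$. Take a Lipschitz $g$ on $Q_{L'+1}$ with $|g-h|\leq\delta$ and cost at most $I(h)+\delta$. Choose $\tau>0$ so small that on $Q_{L'}$ both $h$ and $h^N$ change by at most $\delta$ in time $\tau$, the latter outside an event of probability $e^{-(I(h)+2)N}$. Let $Q\subset Q_{L'+1}$ be a rectangle with rational corners in the interior of $Q_{L'+1}$, which contains $[-L',L']\times[\tau,T-\tau]$ and whose bottom side lies at a time in $(0,\tau]$. By Proposition~\ref{low}, $\cG(Q,g,\delta)$ has probability at least $e^{-N(I(h)+\delta+o(1))}$. On this event, and outside the two exceptional events of much smaller probability, Lemma~\ref{apriori}(a) shows that $|h^N-h|\leq C\delta$ on $Q_L$. Hence $\underline A(h)\leq I(h)$.
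\end{proof}

\begin{proof}[Proof of Proposition~\ref{lip}]
Let $A=\Ast(g)$, $\Lambda=2(A+1)/\delta$ and $F(f)=-\Lambda\bigl(\osc_Q(f-g)-\delta/2\bigr)^+$. Along a subsequence, $Z_N=\E^{\mathrm{st}}e^{NF(h^N)}\geq e^{-N(A+o(1))}$. By \eqref{holder}, the tilted laws $Z_N^{-1}e^{NF}\Pst$ are tight modulo constants. Let $g'$ lie in the support of a limit point. Every neighborhood of $g'$ has tilted probability bounded below along a subsequence, so $\Ast(g')-F(g')\leq A$. This gives the two stated inequalities, and $g'$ is a solution by Proposition~\ref{up}.

It remains to bound its slopes. Fix a label $j$ and times $t<t+\tau$, and let $\Delta=X_j(Nt+N\tau)-X_j(Nt)$. All other trajectories arise from $X_j$ by layers and reflected layers with independent noises. Keep these noises fixed and give $X_j$ the drift $\pm\alpha$ on $[Nt,Nt+N\tau]$, where $\alpha>0$. By \eqref{K}, the resulting change of $h^N$ has oscillation at most $\alpha\tau$. The Cameron--Martin formula yields
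\[
\E^{\mathrm{st}}\bigl[e^{NF}e^{\pm\alpha\Delta-\alpha^2N\tau/2}\bigr]\leq e^{N\Lambda\alpha\tau}Z_N .
\]
So $|\Delta|>(\Lambda+\alpha)N\tau$ has tilted probability at most $2e^{-\alpha^2N\tau/2}$. Therefore $|\partial_tg'|\leq\Lambda$, and $\partial_xg'=R(-\partial_tg')$ is bounded as well.
\end{proof}

\section{Upper bound}\label{secUp}
By translation invariance we take $Q=[0,L]\times[0,T]$.

\subsection{Adding viscosity}
Let $\gamma_s$ be the centered Gaussian density of variance $2s$. Let $\zeta$ be the centered stationary Gaussian process on $\R$ with spectral density $(1-e^{-2s\xi^2})/(2\pi\xi^2)$. A \emph{smoothing step} maps a path $Y$ to $Y'=\gamma_s*Y+\zeta$, with $\zeta$ independent of $Y$. This is the additive stochastic heat equation run for a duration $s$. If $Y$ is a Brownian motion, then so is $Y'$ up to a constant, and
\begin{equation}\label{vario}
\E\bigl(Y(a)-Y'(b)\bigr)^2=(\gamma_s*|\cdot|)(a-b).
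\end{equation}
The law of $(Y,Y')$ modulo constants is therefore symmetric, and a smoothing step can be run backwards by the same rule.

The \emph{viscous system} starts from a Brownian motion $X_0$ and is defined by
\begin{equation}\label{viscous}
Y_j=\gamma_s*X_{j-1}+\zeta_j,\qquad X_j=\cL(Y_j,B_j),\qquad 1\leq j\leq M,
\end{equation}
with independent noises. For $s=0$ it is the stationary field. Let $F:\R^n\to(-\infty,0]$ be a $C^2$ function with bounded first and second derivatives, invariant under adding a common constant to its arguments. For labels $0\leq j_i\leq M$ and times $t_i$, set
\[
Z_N(s)=\E\exp\bigl(NF(X_{j_1}(t_1)/N,\ldots,X_{j_n}(t_n)/N)\bigr).
\]

\begin{prop}\label{compare}
There is a constant $C_F$, depending only on $F$, such that for $N\geq1$,
\begin{equation}
|\log Z_N(s)-\log Z_N(0)|\leq C_F\sqrt{Ms}.
\end{equation}
\end{prop}

\begin{proof}
Write $G$ for the exponential, as a function of the $n$ observed positions. Then $G\leq1$ and $|\partial_i\partial_lG|\leq CG$. Each of the $2M$ steps in \eqref{viscous} has a derivative $K$ when run forwards and a derivative $\hat K$ when run backwards. For a layer these are \eqref{K} and \eqref{Khat}, and for a smoothing step both are convolution with $\gamma_s$.

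\emph{Interpolation.} Let the steps have separate durations $s_1,\ldots,s_M>0$, and vary $s_m$. Put $(Y,Y')=(X_{m-1},Y_m)$. A position $X_{j_i}(t_i)$ with $j_i<m$ is a functional of $Y$ and of the noises of the backward steps. Its derivative in $Y$ is the probability measure $\psi_m^i=\delta_{t_i}\hat K\cdots\hat K$. A position $X_{j_l}(t_l)$ with $j_l\geq m$ is a functional of $Y'$ and of the noises of the forward steps, with derivative $\pi_m^l=\delta_{t_l}K\cdots K$. All these noises are independent of $(Y,Y')$, and their laws do not involve $s_m$.

Since $G$ is invariant under a common shift, the covariance of $Y(a)$ and $Y'(b)$ may be taken as $-\frac12$ times \eqref{vario}. Its derivative in $s_m$ is $-\gamma_{s_m}(a-b)$, and the covariances within $Y$ and within $Y'$ do not change. Gaussian interpolation gives
\begin{equation}\label{interp}
\partial_{s_m}\E G=-\sum_{j_i<m\leq j_l}\E\bigl[\partial_i\partial_lG\;\ell_m^{il}\bigr],\qquad
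\ell_m^{il}=\iint\gamma_{s_m}(a-b)\,\psi_m^i(\D a)\,\pi_m^l(\D b).
\end{equation}
To justify this, replace $Y$ and $Y'$ by their linear interpolations on a finite grid, extended by constants. The finite-dimensional formula then applies and involves only the mixed derivatives. As the grid exhausts $\R$, all paths converge locally uniformly. The measures $\psi_m^i$ and $\pi_m^l$ converge weakly, because the kernels have uniform exponential tails. Dominated convergence gives \eqref{interp}, integrated in $s_m$. The same reasoning shows that its right-hand side is continuous in the durations, and that $\E G$ is continuous up to duration zero.

\emph{The local time.} Now let all durations equal $s$, and fix $i,l$ and a realization of the whole system. Number the steps between the labels $j_i$ and $j_l$ by $v$. Let $\Psi_v$ be the distribution function of $\delta_{t_i}\hat K\cdots\hat K$ after step $v$. Both kinds of step satisfy the duality relation
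\[
\hat K\bigl(t',(-\infty,t]\bigr)=K\bigl(t,[t',\infty)\bigr).
\]
For a layer, both sides equal $1-e^{-\int_{t'}^tc}$ if $t'<t$ and vanish otherwise. It follows that $\Psi_v=K_v\Psi_{v-1}$.

Let $W$ be the Markov chain that starts from $t_l$ and moves downwards, with $W_{v-1}\sim K_v(W_v,\cdot)$. Then $\Psi_v(W_v)$ is a martingale in decreasing $v$ with values in $[0,1]$. The variances of its increments therefore add up to at most $1/4$. At a smoothing step, $W_{v-1}=W_v+\sqrt{2s}\,\xi$ with $\xi$ standard normal. Given $W_v$, the covariance of $\Psi_{v-1}(W_{v-1})$ with $\xi$ is $\sqrt{2s}\,(\gamma_s*\Psi_{v-1})'(W_v)$, and its square is a lower bound for the conditional variance. At the $m$th smoothing step the mean of $(\gamma_s*\Psi_{v-1})'(W_v)$ is $\ell^{il}_m$. By the inequalities of Jensen and Cauchy--Schwarz,
\[
\sum_m2s\,(\ell_m^{il})^2\leq\frac14,\qquad\sum_m\ell_m^{il}\leq\sqrt{\frac M{8s}} .
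\]
This holds for every realization. Summing \eqref{interp} over $m$ gives $|\partial_s\log Z_N(s)|\leq C\sqrt{M/s}$, and we integrate in $s$.
\end{proof}

\subsection{Large deviations of the viscous system}
We take $M=LN$, $s=\e N$ and observation points $(j_i,t_i)=Nz_i$ with $z_i\in Q$. We write $F(h)=F(h(z_1),\ldots,h(z_n))$. Consider continuous functions $h$ on $[0,L]\times\R$ such that $p=-\partial_th\in L^\infty_xL^2_t$ and $\partial_tp,\partial_xh\in L^2$. For these we define $E$ and $I_\e$ by
\begin{equation}\label{pde}
\partial_xh=R(p)+\e\,\partial_t^2h+E,\qquad I_\e(h)=\frac12\int_\R p(0,t)^2\,\D t+\frac1{4\e}\iint E^2 .
\end{equation}

\begin{prop}\label{viscousLD}
For fixed $\e>0$, $\ \limsup_NN^{-1}\log Z_N(\e N)\leq\sup_h\bigl(F(h)-I_\e(h)\bigr)$.
\end{prop}

\begin{proof}
We use Gaussian isoperimetry in the manner of \cite{Led}. The system is a function of the Gaussian input $\omega=(X_0,(\zeta_j),(B_j))$, with $X_0(0)=0$.

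\emph{Typical inputs.} Let $u_j^q$ be the gap produced by the $j$th layer when its input is changed to $Y_j(t)-qt$. For each $j$ it is a stationary ergodic diffusion with mean $R(q)$ and a law independent of $j$ and $N$. Its average over $(j,t)\in ND$ therefore converges to $R(q)$ in $L^1$, for every rectangle $D$.

Also $h^N(z_i)\to0$ in probability. To see this, let $\varphi_N=N^{-1}\varphi(\cdot/N)$ for a smooth compactly supported probability density $\varphi$, and write
\[
\langle\varphi_N,X_j-X_{j-1}\rangle=\langle\varphi_N,u_j^0\rangle+\langle\gamma_s*\varphi_N-\varphi_N,X_{j-1}\rangle+\langle\varphi_N,\zeta_j\rangle .
\]
In $L^1$ the first term is $o(1)$ and the second is $O(N^{-1/2})$. The third terms are independent and centered, with bounded variance. Finally, $X_j(t_i)-\langle\varphi_N,X_j\rangle$ is of order $\sqrt N$.

By a diagonal argument there are events $\mathcal A_N$ with probability tending to one on which these convergences hold uniformly, for each rational $q$ and $D$.

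\emph{Shifted inputs.} Let $\omega\in\mathcal A_N$, and add a shift $(a,(b_j),(w_j))$ whose squared Cameron--Martin norm is at most $2AN$:
\[
\|a'\|^2+\sum_j\bigl(\|b_j\|_H^2+\|w_j'\|^2\bigr)\leq2AN,\qquad
\|b\|_H^2=\int\frac{\xi^2|\hat b(\xi)|^2}{1-e^{-2s\xi^2}}\frac{\D\xi}{2\pi}.
\]
Here $\|\cdot\|$ is the $L^2(\R)$ norm. Note that $\|b\|_H^2\geq\max(\|b\|^2/2s,\|b'\|^2)$. Let $d_j$ be the resulting change of $Y_j$ and $e_j$ that of the gap $X_j-Y_j$. Then $d_1=\gamma_s*a+b_1$ and
\begin{equation}\label{rec}
d_{j+1}=\gamma_s*(d_j+e_j)+b_{j+1},\qquad e_j'=-c_je_j-d_j'+w_j',
\end{equation}
with $c_j(t)\in[c_-,c_+]$. In particular $\|e_j\|+\|e_j\|_\infty\leq C(\|d_j'\|+\|w_j'\|)$.

Differentiate the first equation in \eqref{rec} and take Fourier transforms. With $\lambda=e^{-s\xi^2}$ we have $|\lambda y+y'|^2\leq\lambda|y|^2+|y'|^2/(1-\lambda)$ and $\xi^2\lambda^2/(1-\lambda)\leq1/s$. Hence
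\[
\|d_{j+1}'\|^2+\langle d_j',d_j'-\gamma_s*d_j'\rangle\leq\|d_j'\|^2+\frac2s\|e_j\|^2+4\|b_{j+1}\|_H^2 .
\]
Since $M/s=L/\e$, Gronwall's lemma gives
\begin{equation}\label{energy}
\max_j\|d_j'\|^2+\sum_j\langle d_j',d_j'-\gamma_s*d_j'\rangle\leq CN .
\end{equation}

\emph{The limit.} Take any sequence of such inputs and shifts, and put $f^N(x,t)=N^{-1}d_{Nx}(Nt)$ and $p^N=-\partial_tf^N$. By \eqref{energy}, $p^N$ is bounded in $L^\infty_xL^2_t$ and
\begin{equation}\label{freq}
\iint N\bigl(1-e^{-\e\xi^2/N}\bigr)|\hat p^N(x,\xi)|^2\,\D\xi\,\D x\leq C .
\end{equation}
By \eqref{rec}, averages of $f^N$ against a test function in $t$ are asymptotically equicontinuous in $x$. So along a subsequence $f^N$ converges locally uniformly to some $h$, and $h(0,\cdot)$ is the limit of $N^{-1}a(N\cdot)$. By \eqref{freq}, $p^N\to p=-\partial_th$ in $L^2_{\mathrm{loc}}$ and $\partial_tp\in L^2$. We may also assume that $b_{Nx}(Nt)$ converges weakly in $L^2$ to some $E$.

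Comparing the shifted gap with $u_j^q$, we get
\[
|u_j^0+e_j-u_j^q|(t)\leq\int_0^\infty e^{-c_-t'}\,|d_j'+q-w_j'|(t-t')\,\D t' .
\]
On average over $(j,t)\in ND$, the contribution of the $w_j'$ is $O(N^{-1/2})$. Thus the average of $e_j$ over $ND$ differs from $R(q)$ by at most $C$ times the average of $|p-q|$ over $D$, plus $o(1)$. Approximating $p$ by step functions shows that $e_{Nx}(Nt)$ converges weakly to $R(p)$. Therefore \eqref{rec} passes to the limit \eqref{pde}, and $I_\e(h)\leq A$ by weak lower semicontinuity. Since $\|e_j\|_\infty=O(\sqrt N)$, the observed positions divided by $N$ converge to $h(z_i)$.

Now let $y\geq0$ and $0\leq A<\inf\{I_\e(h):F(h)\geq-y\}$. For large $N$, no input within Cameron--Martin distance $\sqrt{2AN}$ of $\mathcal A_N$ can have $F\geq-y$. Borell's inequality \cite{Bor} gives $\Pb(F\geq-y)\leq e^{-AN}$. The claim follows by dividing the range of $F$ into short intervals.
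\end{proof}

\subsection{Vanishing viscosity}
\begin{proof}[Proof of Proposition~\ref{up}]
Let $A=\Ast(g)<\infty$. Let $z_0=(0,0),z_1,z_2,\ldots$ be dense in $Q$, and
\[
F_n(h)=-n\sum_{i=1}^n\Bigl(\sqrt{1+\bigl[(h-g)(z_i)-(h-g)(z_0)\bigr]^2}-1\Bigr).
\]
As $F_n(g)=0$, we have $\limsup N^{-1}\log Z_N(0)\geq-A$ for this function. Propositions~\ref{compare} and~\ref{viscousLD} give
\[
\sup_h\bigl(F_n(h)-I_\e(h)\bigr)\geq-A-C_{F_n}\sqrt{L\e}.
\]
Choose $\e=\e_n\to0$ so fast that the last term tends to zero. We obtain functions $h_n$, normalized by $h_n(z_0)=g(z_0)$, with $I_\e(h_n)\leq A+o(1)$ and $h_n(z_i)\to g(z_i)$ for every $i$.

Dropping the index, the pressure of $h_n$ satisfies
\begin{equation}\label{peq}
\partial_xp+\partial_tR(p)=\partial_t(\e\partial_tp-E).
\end{equation}
Since $p\in L^2_xH^1_t\cap H^1_xH^{-1}_t$, the chain rule is valid. Multiplying by $p$ shows that $\sup_x\int p^2\,\D t+\e\iint(\partial_tp)^2\leq C$. Hence $\e\partial_tp$ and $E$ are $O(\sqrt\e)$ in $L^2$, and $\partial_xh_n$ is bounded in $L^2$. So the $h_n$ are equicontinuous, and a subsequence converges locally uniformly to an extension $h$ of $g$. If $\alpha'\in C_c^\infty(\R)$ and $\beta'=\alpha'R'$, then
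\[
\partial_x\alpha(p)+\partial_t\beta(p)=\partial_t\bigl(\alpha'(p)(\e\partial_tp-E)\bigr)-\alpha''(p)\,\partial_tp\,(\e\partial_tp-E).
\]
The first term tends to zero in $H^{-1}$ and the second is bounded in $L^1$. By Lemma~\ref{compact}, the pressures converge in $L^1_{\mathrm{loc}}$ along a subsequence. Thus $h$ is a solution.

Let $\theta(x,t,k)$ be smooth with values in $[0,1]$ and compact support in $Q^\circ\times\R$. Let $\chi(t)$ be smooth and nonincreasing, equal to $1$ for $t\leq-\lambda$ and to $0$ for $t\geq0$. Put
\[
\alpha=\chi\frac{p^2}2+\int\theta\,(p-k)^+\D k,\qquad
\beta=\chi\,\eta(R(p))+\int\theta\,(R(p)-R(k))^+\D k,
\]
as functions of $(x,t,p)$. Then $\beta_p=R'\alpha_p$ and $0\leq\alpha_{pp}\leq1$. Multiplying \eqref{peq} by $\alpha_p$ and integrating gives
\[
\Bigl[\int\alpha\,\D t\Bigr]_{x=0}^{x=L}-\iint(\alpha_x+\beta_t)
=-\iint(\alpha_{pp}\,\partial_tp+\alpha_{pt})(\e\partial_tp-E)\leq\frac1{4\e}\iint E^2+O(\sqrt\e).
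\]
We discard the nonnegative term at $x=L$ and add $\frac12\int_0^Tp(0,t)^2\D t$ to both sides. The result is
\[
\frac12\int_0^Tp(0,t)^2\D t+\iint|\chi'|\,\eta(R(p))+\int\mu_k(\theta(\cdot,k))\,\D k\leq I_\e(h_n)+O(\sqrt\e).
\]
By lower semicontinuity, the left-hand side evaluated at $h$ is at most $A$. By Jensen's inequality its second term is at least $\int\eta(\partial_x\bar h)\,\D x$, where $\bar h=\int|\chi'|h\,\D t$. As $\lambda\downarrow0$, $\bar h$ converges uniformly to $g(\cdot,0)$. Therefore
\[
\Sin(g)+\int\mu_k(\theta(\cdot,k))\,\D k\leq A .
\]
Since $\mu_k(\varphi)$ is continuous in $k$, the supremum of the integral over $\theta$ is $\cJ_Q(g)$.
\end{proof}

\section{Lower bound}\label{secLow}
By (G1) and independence, $\cC(\cdot,g)$ is subadditive when a rectangle is cut by a finite grid. By (G1) and (G2), $\cC(Q,\cdot)$ is lower semicontinuous under uniform convergence. For an affine solution $g$, comparison with the stationary field of the same pressure shows that $\Pb(\cG(Q,g,\delta))\to1$.

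\subsection{Straight shocks}
\begin{lem}\label{entropic}
If $g$ is an entropic straight shock, then $\Pb(\cG(Q,g,\delta))\to1$ for every $\delta>0$.
\end{lem}

\begin{proof}
This is the usual argument for monotone schemes \cite{BS}. Suppose $g$ is the minimum of two affine solutions; the other case is symmetric. By monotonicity, the evolution from the inflow data $g$ stays below each of them up to $o(1)$.

For the bound from below, let $\varphi$ be a mollification of $g$ with $g-\delta/2\leq\varphi\leq g$. The point $(\partial_x\varphi,-\partial_t\varphi)$ lies on the chord joining $(R(p_\pm),p_\pm)$. The condition $\Theta\leq0$ says that the graph of $P$ lies below this chord. Hence $\partial_t\varphi+P(\partial_x\varphi)\leq0$.

Cut $Q$ into rectangles $D$ with sides of order $r$. Let $\ell$ be the tangent plane of $\varphi$ at the lower left corner $(a,b)$ of $D$. Then $|\varphi-\ell|\leq Cr^2$ on $D$, and $\ell=\ell_0-\kappa(t-b)$ with an affine solution $\ell_0$ and some $\kappa\geq0$. Up to any time $t_0$ we have $\ell\geq\ell_0-\kappa(t_0-b)$, with equality at time $t_0$. So on $\cG(D,\ell_0,r^2)$, inflow data that are at least $\varphi-\delta'$ produce a profile that is at least $\varphi-\delta'-Cr^2$ on $D$. These finitely many events all occur with probability tending to one. An up-right chain contains $O(1/r)$ rectangles, so the total loss is $O(r)$, which is below $\delta/2$ for small $r$.
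\end{proof}

\begin{lem}\label{straight}
For every straight shock, $\cC(Q,g)\leq\cJ_Q(g)$.
\end{lem}

\begin{proof}
For entropic shocks this is Lemma~\ref{entropic}. Let $g$ be anti-entropic. Then $-g(-\,\cdot)$ is entropic, and its inflow data on $-Q$ correspond to the values of $g$ on the top and right sides of $Q$. The reflection symmetry of $\Pst$, Lemma~\ref{entropic} and (G1) give
\[
\Pst\bigl(\osc_Q(h^N-g)\leq4\delta\bigr)\geq e^{-N(\Sout(g)+o(1))}.
\]
On this event, with $h^N$ normalized to equal $g$ at the lower left corner, the inflow data are within $4\delta$ of $g$. By (G2), $\cG(Q,g,8\delta)$ occurs as well. These two events are independent, and the exponential rate of the first tends to $\Sin(g)$ as $\delta\downarrow0$. Hence
\[
\cC(Q,g)\leq\Sout(g)-\Sin(g)=\int\mu_k(Q)\,\D k=\cJ_Q(g),
\]
where we used $\int\mu_k\,\D k=\partial_t\eta(R(p))+\partial_x(p^2/2)$.

In general, the analytic function $\Theta$ has finitely many zeros $p_-=k_0,k_1,\ldots,k_n=p_+$ between the two pressures, listed in monotone order. Each pair $(k_{i-1},k_i)$ forms a straight shock with the same speed and the same function $\Theta$, and it is entropic or anti-entropic. Place these shocks on parallel lines a distance $\lambda$ apart. This gives a solution $g_\lambda$, and $g_\lambda\to g$ uniformly as $\lambda\downarrow0$. In a fine grid each rectangle meets at most one of the lines, so $\cC(Q,g_\lambda)\leq\cJ_Q(g_\lambda)$. The lines are not parallel to the axes, so $\cJ_Q(g_\lambda)\to\cJ_Q(g)$. Lower semicontinuity finishes the proof.
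\end{proof}

\subsection{General profiles}
\begin{proof}[Proof of Proposition~\ref{low}]
We use the measure $|\mu|$, the jump set $J$ and the tangent profiles $g_z$ of Appendix~\ref{app}. Let $U$ be a neighborhood of $Q$ with $|\mu|(U)<\infty$. Fix $\delta>0$, and take $\Lambda$ and $\kappa$ from Lemma~\ref{flat}. Tile $Q$ by squares $D$ of small side $r$, and let $D^*$ be the concentric ball of radius $\Lambda r$. Call $D$ \emph{flat} if $g$ is within $\delta r$ of an affine solution on $D$. Every other square has $|\mu|(D^*)\geq\kappa r$. The balls have bounded overlap, so there are at most $n_0/r$ nonflat squares, with $n_0$ independent of $r$.

Fix $\delta'>0$. Call a point $z$ \emph{good at scale $r$} if it has a tangent profile $g_z$ and if, for every square $D$ of side $r$ with $z\in D^*$,
\begin{equation}\label{good}
\sup_D|g-g_z|\leq\delta r,\qquad\cJ_D(g_z)\leq\cJ_D(g)+\delta'r .
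\end{equation}
A point with a tangent profile is good at all small scales. Indeed, after rescaling around $z$ the squares range over a compact family, the cost of $g_z$ is continuous in the square, and the cost in an open set is lower semicontinuous under $L^1$ convergence of the pressure. By Theorem~\ref{structure}, $|\mu|$-almost every point of $J$ has a tangent profile.

Call $D$ \emph{bad} if it is not flat and $D^*$ contains no good point. Then $D^*$ is contained in
\[
U_r=\bigl\{z\in U:\ z\text{ is not good at scale }r,\ \ |\mu|(B(z,2\Lambda r))\geq\kappa r\bigr\}.
\]
For small $r$, almost every point of $J$ leaves $U_r$ by the first condition, and every point outside $J$ leaves it by the second. So $|\mu|(U_r)\to0$, and the number of bad squares is $o(1/r)$.

We now assign a profile $g_D$ to each square. For a flat square it is the approximating affine solution. For a bad square it is a value of $g$ on $D$, viewed as a constant solution. For the other squares it is $g_z$, with $z\in D^*$ good. Then $|g-g_D|\leq\delta r$ on $D$, except on bad squares, where $|g-g_D|\leq Cr$ because $g$ is Lipschitz. By independence, Lemma~\ref{straight} and \eqref{good},
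\[
\liminf_{N\to\infty}\frac1N\log\Pb\Bigl(\bigcap_D\cG(D,g_D,\delta r)\Bigr)\geq-\sum_D\cJ_D(g_D)\geq-\cJ_Q(g)-n_0\delta' .
\]
On this event, consider the evolution in $Q$ with inflow data $g$. By (G1), its distance from $g$ on a square $D$ exceeds that on the inflow sides of $D$ by at most $2\sup_D|g-g_D|+\delta r$. These increments add only along up-right chains, which contain $O(1/r)$ squares. The total distance is therefore at most $C\delta+o(1)$ as $r\downarrow0$, with $C$ depending only on $Q$. Choose $\delta'=\delta/n_0$, then $r$ small, and finally let $\delta\downarrow0$.
\end{proof}

\begin{rem}\label{remJV}
At $\mathcal H^1$-almost every $z\in J$ one has $|\mu|(B(z,r)\setminus J)=o(r)$. So in \eqref{good}, and hence in Proposition~\ref{low}, the cost of $g$ can be replaced by its part carried by $J$. For a locally Lipschitz $h$ of finite cost, comparison with $I\geq\cJ_\Omega$ then shows that the whole cost is carried by $J$. For the Burgers flux this concentration property is a theorem of Marconi \cite{Marc}. If $P$ is convex or concave, every straight shock is entropic or anti-entropic. Then $\int\mu_k^+\D k=(\int\mu_k\D k)^+$ on $J$, and $\cJ$ is the functional of Jensen and Varadhan.
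\end{rem}

\section{Tagged particle}\label{secTag}
\begin{proof}[Proof of Theorem~\ref{tagged}]
We apply Theorem~\ref{main} with $h_0=0$, $T=1$ and $N=t$. Being convex, analytic and not affine, $R$ is strictly convex. The function $\Phi$ is convex and nondecreasing on $\R$. The choice $\sigma=1/R'(0)$ shows that it is finite and that it vanishes for $y\leq0$.

Let $y>0$ and take $\sigma$ with a finite integral. Then $y+k-\sigma R(k)$ is concave and has two zeros $p_+<0<p_-$. Put
\[
h(x,t)=\Bigl(\min_\pm\bigl\{R(p_\pm)(x+\sigma)-p_\pm t\bigr\}\Bigr)^+ .
\]
This is a triangular bump that starts from the point $(-\sigma,0)$ and has $h(0,1)=y$. Its two feet are entropic shocks, since $R$ is convex. By \eqref{Theta}, its apex costs $\int(y+k-\sigma R(k))^+\D k$. With the continuity of $\Phi$, this gives the lower bound on the probability.

For the upper bound, by \eqref{defI} it suffices to show the following. If $g$ is a Lipschitz solution of finite cost on a large $Q_L$, with $g(\cdot,0)\leq\delta$ and $g(0,1)\geq y-\delta$, then $\cJ_{Q_L}(g)\geq\Phi(y-2\delta)$. Let
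\[
H(t)=\max\{g(x,t):-a+c_+t\leq x\leq b\}.
\]
We choose $a>c_+$ and $b>0$ so that $g$ is differentiable and satisfies \eqref{HJ} at almost every point of the two edges. The function $H$ is Lipschitz.

Consider a typical time $t$ with $H'(t)>0$, and a maximizer $z=(x,t)$. It cannot lie on an edge. On the left edge we would have $\partial_xg\leq0$ and $H'=c_+\partial_xg-P(\partial_xg)\leq0$. On the right edge we would have $\partial_xg\geq0$ and $H'=-P(\partial_xg)\leq0$. Hence every blow-up limit $\tilde g$ of $g$ at $z$ satisfies $\tilde g(x',t')\leq H'(t)\,t'$ on $\R^2$, with equality at the origin. An affine solution with this property has zero slopes, contradicting $H'(t)>0$. So $z\in J$ by Lemma~\ref{flat}.

The points of $J$ without a tangent profile occur only at a null set of times. Thus $\tilde g$ is a straight shock. It is the minimum of two planes, and along its line it grows at rate $\sigma R(p_-)-p_-=H'(t)$. By \eqref{Theta}, $\Theta(k)=H'(t)+k-\sigma R(k)$. This concave function is negative outside $[p_+,p_-]$, so the cost per unit time at $z$ is at least $\Phi(H'(t))$. By Theorem~\ref{structure}, the area formula and Jensen's inequality,
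\[
\cJ_{Q_L}(g)\geq\int_0^1\Phi(H'(t))\,\D t\geq\Phi(H(1)-H(0))\geq\Phi(y-2\delta).
\]

Finally, $k-R(k)/\kappa_2=-\kappa_3k^2/(2\kappa_2)+O(k^3)$. The choice $\sigma=1/\kappa_2$ gives $\Phi(y)\leq(\frac43+o(1))k_0y$ with $k_0=(2\kappa_2y/\kappa_3)^{1/2}$. For the converse, integrate $y+k-\sigma R(k)$ over the interval $[-k_0,k_1]$, where $k_1\sim k_0$ is chosen so that $R$ has integral zero on it. The result does not depend on $\sigma$ and equals $(\frac43+o(1))k_0y$.
\end{proof}

\appendix
\section{Solutions with finite entropy production}\label{app}
Since $R'$ is analytic and not constant, it takes each value only on a discrete set. The first lemma is Tartar's compactness theorem \cite{Tar}, in a form that allows unbounded functions.

\begin{lem}\label{compact}
Let $p_n$ be bounded in $L^2_{\mathrm{loc}}(U)$. Suppose that, whenever $\alpha'\in C_c^\infty(\R)$ and $\beta'=\alpha'R'$, the sequence $\partial_x\alpha(p_n)+\partial_t\beta(p_n)$ is the sum of a locally bounded sequence of measures and a sequence tending to zero in $H^{-1}_{\mathrm{loc}}$. Then a subsequence of $p_n$ converges in $L^1_{\mathrm{loc}}$.
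\end{lem}

\begin{proof}
The functions $\alpha,\beta$ are bounded, so these sequences are precompact in $H^{-1}_{\mathrm{loc}}$ by Murat's lemma. Let $\Gamma(k)$ be the mass of $(k,\infty)$ under the Young measure of a subsequence at a typical point. The div-curl lemma, applied to two such pairs, gives
\[
\iint\alpha_1'(k)\alpha_2'(l)\bigl(R'(l)-R'(k)\bigr)\,\Gamma(k\vee l)\bigl(1-\Gamma(k\wedge l)\bigr)\,\D k\,\D l=0 .
\]
Hence $\Gamma(l)(1-\Gamma(k))=0$ for almost all $k<l$, and the Young measure is a point mass.
\end{proof}

Let now $g$ be a Lipschitz solution in $U$ with $\cJ_U(g)<\infty$. Then $\mu_k=0$ for $|k|>\|p\|_\infty$. If $0\leq\varphi\leq\chi\leq1$ are test functions, then $\mu_k(\varphi)\geq\mu_k(\chi)-\mu_k^+(U)$. So $\mu_k$ is a signed measure for almost every $k$, and $|\mu|=\int|\mu_k|\,\D k$ is locally finite. As divergences of bounded vector fields, the $\mu_k$ do not charge $\mathcal H^1$-null sets \cite{CF}. We set
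\[
J=\Bigl\{z\in U:\limsup_{r\downarrow0}r^{-1}|\mu|(B(z,r))>0\Bigr\}.
\]

\begin{lem}\label{flat}
For every $\delta>0$ there are $\Lambda,\kappa>0$ with the following property. If $D$ is a square with center $z$ and side $r$, $B(z,\Lambda r)\subset U$ and $|\mu|(B(z,\Lambda r))<\kappa r$, then $g$ is within $\delta r$ of an affine solution on $D$. In particular, at a point outside $J$ every blow-up limit of $g$ is an affine solution.
\end{lem}

\begin{proof}
Otherwise take counterexamples with $\Lambda=n$ and $\kappa=1/n$, and rescale them to the unit square.  By Lemma~\ref{compact}, a subsequence converges to a Lipschitz solution on $\R^2$ with $\mu_k=0$ for all $k$. Differentiating in $k$ gives $(\partial_x+R'(k)\partial_t)\mathbf 1_{p>k}=0$ for almost every $k$. Let $k<l$ be two such levels with $R'(k)\neq R'(l)$. The set $\{p>l\}$ is invariant in one direction. It is contained in $\{p>k\}$, which is invariant in another direction. So either the first set is null or the second has full measure. Hence $p$ is constant, a contradiction.
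\end{proof}

The last statement is the main theorem of De Lellis, Otto and Westdickenberg \cite{DOW}, in two dimensions. It concerns bounded weak solutions whose entropy production is a measure of arbitrary sign. Its nondegeneracy assumption holds because the level sets of $R'$ are discrete.

\begin{thm}[\cite{DOW}]\label{structure}
The set $J$ is $\mathcal H^1$-rectifiable. At $\mathcal H^1$-almost every $z\in J$, the functions $p(z+r\,\cdot)$ converge in $L^1_{\mathrm{loc}}$, as $r\downarrow0$, to a function that is constant on each side of the tangent line of $J$. On $J$ the entropy production is given by the jump formula for these two values.
\end{thm}

At such a point, $r^{-1}(g(z+r\,\cdot)-g(z))$ converges locally uniformly to a straight shock or an affine solution. We translate this limit so that it passes through $(z,g(z))$, and call it the \emph{tangent profile} $g_z$. The jump formula is then \eqref{Theta}.

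\begin{thebibliography}{99}
\bibitem{BS} G. Barles and P.~E. Souganidis (1991). Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} \textbf{4} 271--283.
\bibitem{BBMN} G. Bellettini, L. Bertini, M. Mariani and M. Novaga (2010). $\Gamma$-entropy cost for scalar conservation laws. \emph{Arch. Ration. Mech. Anal.} \textbf{195} 261--309.
\bibitem{Bor} C. Borell (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} \textbf{30} 207--216.
\bibitem{CF} G.-Q. Chen and H. Frid (1999). Divergence-measure fields and hyperbolic conservation laws. \emph{Arch. Ration. Mech. Anal.} \textbf{147} 89--118.
\bibitem{DDV} S. Das, D. Dauvergne and B. Vir\'ag (2024). Upper tail large deviations of the directed landscape. Preprint.
\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg (2003). Structure of entropy solutions for multi-dimensional scalar conservation laws. \emph{Arch. Ration. Mech. Anal.} \textbf{170} 137--184.
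\bibitem{DZ} A. Dembo and O. Zeitouni (1998). \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, New York.
\bibitem{DGP} J. Diehl, M. Gubinelli and N. Perkowski (2017). The Kardar--Parisi--Zhang equation as scaling limit of weakly asymmetric interacting Brownian motions. \emph{Comm. Math. Phys.} \textbf{354} 549--589.
\bibitem{FSW} P.~L. Ferrari, H. Spohn and T. Weiss (2015). Scaling limit for Brownian motions with one-sided collisions. \emph{Ann. Appl. Probab.} \textbf{25} 1349--1382.
\bibitem{HW} J.~M. Harrison and R.~J. Williams (1990). On the quasireversibility of a multiclass Brownian service station. \emph{Ann. Probab.} \textbf{18} 1249--1268.
\bibitem{Jen} L. Jensen (2000). Large deviations of the asymmetric simple exclusion process in one dimension. Ph.D. thesis, New York University.
\bibitem{Kah} J.-P. Kahane (1986). Une in\'egalit\'e du type de Slepian et Gordon sur les processus gaussiens. \emph{Israel J. Math.} \textbf{55} 109--110.
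\bibitem{LNS} B. Landon, C. Noack and P. Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. arXiv:2011.12812.
\bibitem{LS} B. Landon and P. Sosoe. Upper tail bounds for stationary KPZ models. arXiv:2208.01507.
\bibitem{Led} M. Ledoux (1996). Isoperimetry and Gaussian analysis. \emph{Lecture Notes in Math.} \textbf{1648} 165--294. Springer, Berlin.
\bibitem{Marc} E. Marconi (2022). The rectifiability of the entropy defect measure for Burgers equation. \emph{J. Funct. Anal.} \textbf{283}.
\bibitem{Mar} M. Mariani (2010). Large deviations principles for stochastic scalar conservation laws. \emph{Probab. Theory Related Fields} \textbf{147} 607--648.
\bibitem{NQR} M. Nica, J. Quastel and D. Remenik (2020). One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} \textbf{8} e63.
\bibitem{OY} N. O'Connell and M. Yor (2001). Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} \textbf{96} 285--304.
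\bibitem{QT} J. Quastel and L.-C. Tsai (2021). Hydrodynamic large deviations of TASEP. arXiv:2104.04444.
\bibitem{Sie} D. Siegmund (1976). The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes. \emph{Ann. Probab.} \textbf{4} 914--924.
\bibitem{Tar} L. Tartar (1979). Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV} 136--212. Pitman, Boston.
\bibitem{Var} S.~R.~S. Varadhan (2004). Large deviations for the asymmetric simple exclusion process. \emph{Adv. Stud. Pure Math.} \textbf{39} 1--27.
\bibitem{Vil} Y. Vilensky (2008). Large deviation bounds for the totally asymmetric simple exclusion process. Ph.D. thesis, New York University.
\end{thebibliography}
\end{document}
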